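\documentclass[a4paper,11pt,oneside]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\grd}{g_{\mathrm{rd}}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Nagata dimension and Lipschitz retractions\\ of Hadamard manifolds beyond dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In every dimension $n \ge 4$ we construct a Hadamard manifold of curvature at most $-1$ that has infinite asymptotic dimension, hence infinite Nagata dimension, and does not embed coarsely into Hilbert space. Thus the theorem of J{\o}rgensen and Lang on the Nagata dimension of three-dimensional Hadamard manifolds has no analogue in any higher dimension. Its main consequence nevertheless holds without restriction: we prove that every Hadamard manifold, and more generally every complete CAT(0) space of finite dimension, is an absolute Lipschitz retract, with a constant depending only on the dimension.
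\end{abstract}


\bigskip
In~\cite{JL}, J{\o}rgensen and Lang prove that 3-dimensional Hadamard manifolds have Nagata dimension three, and they deduce from the extension theorem of Lang and Schlichenmaier~\cite{LS} that these manifolds are absolute Lipschitz retracts. As usual, a {\em Hadamard manifold\/} is a complete, simply connected Riemannian manifold with sectional curvature $\sec \le 0$; the other notions are recalled below. Papasoglu and Swenson~\cite{PS} have extended the dimension bound to all 3-manifolds with a proper metric and a convex geodesic bicombing. From dimension four on, both conclusions were known only under further hypotheses, such as pinched negative curvature or homogeneity~\cite{LPS, LS}. Whether every Hadamard manifold has finite Nagata dimension is recorded as an open question in~\cite{Ba, LSU}. Singular CAT(0) spaces of low dimension can have infinite asymptotic dimension, as is shown by Kondo's cones over expanders~\cite{Ko} (see also~\cite{FM}) and Stadler's cones over hyperbolic surfaces~\cite{Sta}. However, the vertices of these cones are not manifold points, and expanders do not embed coarsely into any Hadamard manifold~\cite{G}.

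In this note, we decide in all dimensions whether the two conclusions of~\cite{JL} persist. The first fails already in dimension four: there is a Hadamard 4-manifold with $\sec \le -1$ that has infinite asymptotic dimension and admits no coarse embedding into Hilbert space (see Theorem~\ref{thm:negative}). A variant has $-1 \le \sec \le 0$ and infinite Nagata dimension (see Theorem~\ref{thm:bounded}), so neither half of the pinching condition in~\cite{LS} can be dropped. The second conclusion always holds: every complete CAT(0) space of dimension $n$ is an absolute $C(n)$-Lipschitz retract (see Theorem~\ref{thm:alr}). In view of the examples, this cannot be deduced from a bound on the Nagata dimension, and our proof is variational instead.

The distance spheres of the examples form an expanding family of metrics on $S^3$ with an upper curvature bound. The main point is that, within such a family, a totally geodesic surface can be replaced by the double of a subsurface (see Lemma~\ref{lem:double}). Several other ingredients have precedents. Coning off a CAT(1) space with rich small-scale geometry is the idea of~\cite{Ko, Sta}, and slowly varying warped products were used by Farrell and Jones~\cite{FJ}. Repeated doubling along separated sets is in the spirit of Laakso~\cite{La}, and Lemma~\ref{lem:graph} is a counting argument of a kind familiar from distance sketching (compare~\cite{EHK}). Spaces of bounded geometry that contain no expanders, even weakly, and yet fail to embed coarsely into Hilbert space were first found by Arzhantseva and Tessera~\cite{AT}.


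\medskip
Let us fix the terminology. A cover of a metric space $X$ is {\em $D$-bounded\/} if its members have diameter at most $D$, and it has {\em $s$-multiplicity} at most $m$ if no closed ball of radius $s$ meets more than $m$ members. The space has finite {\em asymptotic dimension} if there is an $m$ such that for each $s > 0$ some $D(s)$-bounded cover has $s$-multiplicity at most $m$, and finite {\em Nagata dimension} if moreover one can take $D(s) = cs$ for a constant $c$. A map $\varphi$ from $X$ to a Hilbert space is a {\em coarse embedding} if $\omega_-(d(x,y)) \le \|\varphi(x) - \varphi(y)\| \le \omega_+(d(x,y))$ for two nondecreasing unbounded functions $\omega_\pm \colon [0,\infty) \to [0,\infty)$.

A {\em collar} of width $2a$ of a closed hypersurface $\Sigma$ in a Riemannian manifold is a neighbourhood isometric to the Riemannian product $\Sigma \times [-a,a]$, with $\Sigma$ corresponding to $\Sigma \times \{0\}$. A subset of a CAT(1) space is {\em $\pi$-convex} if it contains every geodesic of length less than $\pi$ between two of its points. We refer to~\cite{AKP, BH} for the basic facts on spaces with upper curvature bounds.

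The following lemma will serve as the obstruction to coarse embeddings.

\begin{lem} \label{lem:graph}
Let $(V,E)$ be a finite simple graph with $|E| \ge 100\,|V| > 0$. Then there is a partition $E = E_0 \cup E_1$ with the following property. If $\varphi$ maps $V$ into a Hilbert space and $\|\varphi(u) - \varphi(v)\| \le 1$ for all $uv \in E_0$, then $\|\varphi(u) - \varphi(v)\| \le 300$ for some $uv \in E_1$.
\end{lem}

\begin{proof}
Assign the edges independently and uniformly at random to $E_0$ or $E_1$. For $U \subset V$, let $\partial U$ be the set of edges with exactly one end in $U$, and put $\sigma(U) := |E_1 \cap \partial U| - |E_0 \cap \partial U|$. By Hoeffding's inequality, $\sigma(U) \ge |E|/8$ has probability at most $e^{-|E|/128}$. Since $|V| > 200$, we have $2^{|V|}e^{-|E|/128} < \frac12$. Hence there is a partition with $|E_1| \ge |E|/2$ and $\sigma(U) < |E|/8$ for all $U$.

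Suppose that $\varphi$ violates the assertion for this partition. As the Gaussian kernel is positive definite, there is a centred Gaussian vector $(\xi_v)_{v \in V}$ with covariances $c_{uv} = \exp(-10^{-4}\|\varphi(u) - \varphi(v)\|^2)$. Let $U := \{v : \xi_v > 0\}$. An edge $uv$ lies in $\partial U$ with probability $\frac1\pi \arccos c_{uv}$, which is at most $0.01$ on $E_0$ and at least $0.49$ on $E_1$. Thus $\sigma(U)$ has mean at least $0.24\,|E|$, a contradiction.
\end{proof}


We now turn to expanding families of metrics. For Riemannian metrics $g,g'$ on a closed manifold, write $g \preceq g'$ if there is a smooth path of metrics $g_t$ from $g$ to $g'$ such that
\[
\partial_t g_t \ge 0 \quad \text{and} \quad \sec(g_t) < 9 \quad \text{for all $t$.}
\]
Paths can be made stationary near their ends, so this relation is transitive. If $g \preceq g'$ and $\lambda \ge 1$, then $g \preceq \lambda^2 g \preceq \lambda^2 g'$. Let $\grd$ be the metric of the unit sphere $S^3$. We call a closed Riemannian surface $\Sigma$ {\em realizable} if it is isometric to a hypersurface with a collar in $(S^3,g)$ for some $g \succeq \grd$. We write $\lambda\Sigma$ for $\Sigma$ with all lengths multiplied by $\lambda$.

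A collar with metric $h + dz^2$ can be {\em stretched\/} to any larger width through the metrics $h + (1 + t\psi(z))^2dz^2$, where $\psi \ge 0$ is an even bump function. These increase with $t$ and are again products, so stretching is a deformation of the above kind.

\begin{lem} \label{lem:basic}
Every sufficiently large flat square torus is realizable. If $(\Sigma,h)$ is realizable and $h \preceq h'$, then $(\Sigma,h')$ is realizable.
\end{lem}

\begin{proof}
Choose a metric $g \ge \grd$ on $S^3$ for which some embedded torus is flat and square and has a collar. The linear path from $\grd$ to $g$ has bounded curvature, so $\grd \preceq \lambda^2\grd \preceq \lambda^2 g$ for all large $\lambda$.

For the second claim, let $(h_t)_{t \in [0,1]}$ be a path showing that $h \preceq h'$. Stretch the collar of $\Sigma$ to $\Sigma \times [-L,L]$, and deform it through the metrics $h_{t\psi(z/L)} + dz^2$, where $\psi \colon \R \to [0,1]$ is smooth, equal to $1$ near $0$, and supported in $(-1,1)$. This path is nondecreasing. Its curvature tensors differ by $O(1/L)$ from those of the products $h_\tau + dz^2$, so $\sec < 9$ if $L$ is large.
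\end{proof}

The next lemma is the main step. We need it for surfaces in $S^3$, and once for segments in a torus.

\begin{lem} \label{lem:double}
Let $(Z,g)$ be a closed Riemannian manifold with $\sec < 9$ that contains a Riemannian product $N \times (-a,a)$ as an open subset. Suppose that either
\begin{enumerate}
\item[\rm (i)] $N$ is an open interval and $F \subset N$ is a compact interval of length $4$, or
\item[\rm (ii)] $N$ is a closed surface of curvature at most $1$, and $F \subset N$ is a compact subsurface whose nonempty boundary has a collar and normal injectivity radius greater than $1$ in $N$.
\end{enumerate}
Then for every $\lambda > 1$ there is a metric $g'$ with $g \preceq \lambda^2 g'$ such that $(Z,g')$ contains, as a hypersurface with a collar, an isometric copy of the double of $F$ along $\partial F$.
\end{lem}

\begin{proof}
Write $g = h + dz^2$ on $N \times (-a,a)$, and put $s := d(\,\cdot\,,N \setminus F)$ on $N$. Fix $b \in (0,\frac14]$ such that $F \cap \{s \le b\}$ is isometric to $\partial F \times [0,b]$. Fix also a smooth even function $\chi \ge 0$, supported in $(-2,2)$ and vanishing near $\pm1$, such that $A(\theta) := \int_0^\theta \chi$ satisfies $A(1) = \frac\pi2$ and $A(2) = \frac{3\pi}4$. Then $\int_0^1 e^{iA} = \alpha + i\alpha'$ with $\alpha,\alpha' \in (0,1)$. The construction depends on a further parameter $\rho > 0$, which is taken sufficiently small.

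We first open a wedge along $F$. Choose a smooth function $f \colon \R \to [0,\infty)$ with $0 \le f' \le 1$ and $f'' \ge -3$ that vanishes on $(-\infty,0]$, is convex on $(-\infty,\frac12]$, is constant on $[1,\infty)$, and satisfies $f(s) = s - \alpha\rho$ on $[\rho,\frac12]$. Then $f(s)$ is a smooth function on $N$, and
\begin{equation} \label{eq:hess}
\Hess f(s) = f''(s)\,ds^2 + f'(s)\Hess s \ge -8f(s)\,h.
\end{equation}
Indeed, $\Hess s$ vanishes for $0 < s \le b$. For $b \le s \le 1$, it vanishes in the direction of $\nabla s$ and is at least $-\tan s \ge -2s$ in the orthogonal direction, by comparison with the unit sphere. So~\eqref{eq:hess} follows from $f(s) \ge s/2$ on $[b,\frac12]$ and $f \ge \frac25$ on $[\frac12,1]$. Now consider the nondecreasing path
\[
g_t := h + w_t^2\,dz^2, \qquad w_t := 1 + t\rho^{-1}\chi(z/\rho)f(s), \qquad t \in [0,1],
\]
which agrees with $g$ outside $F \times [-2\rho,2\rho]$. The slices $N \times \{z\}$ are totally geodesic. Hence every sectional curvature is a convex combination of the curvature of $N$ (in case~(ii)) and a number $-w_t^{-1}\Hess_N w_t(Y,Y)$, where $Y$ is a unit vector tangent to the slice. By~\eqref{eq:hess}, it is at most $8$. Thus $g \preceq g_1$. In the coordinate $\theta := z/\rho$,
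\begin{equation} \label{eq:wedge}
g_1 = h + \bigl(\rho + \chi(\theta)f(s)\bigr)^2 d\theta^2.
\end{equation}
This is a product near each of the two sheets $\{s \ge b,\ \theta = \pm1\}$.

It remains to join these sheets. The region $\{\rho \le s \le b,\ |\theta| \le 2\}$ is the Riemannian product of $\partial F$ with an $(s,\theta)$-rectangle, and we work in this second factor. The map
\[
\Phi(s,\theta) := f(s)\,e^{iA(\theta)} + i\rho\int_0^\theta e^{iA}
\]
is a local isometry into $\C$, because $\partial_s\Phi = e^{iA}$ and $\partial_\theta\Phi = i(\rho + \chi f)e^{iA}$. It is injective on $[\rho,b] \times [0,2]$, where it parametrizes outer normal rays of a convex arc of total turning less than $\pi$. We use $x + iy = \Phi$ as a coordinate there. Note that
\[
\Phi(s,-\theta) = \overline{\Phi(s,\theta)}, \qquad \Phi(s,0) = s - \alpha\rho, \qquad \Phi(s,1) = -\alpha'\rho + is,
\]
and that $|\Phi(s,\theta) - se^{iA(\theta)}| < 3\rho$. Inspecting the images of the boundary curves, one sees that for small $\rho$ the set $\Phi((\rho,b) \times [0,1))$ contains the segment $\{x = 3\rho,\ 0 \le y \le \frac b2\}$, and $\Phi((\rho,b) \times (0,2))$ contains the rectangle
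\[
Q := \bigl\{|x| \le \tfrac b{10},\ \tfrac b2 \le y \le \tfrac{3b}4\bigr\}.
\]
Independently of $\rho$, fix a smooth function $q$ equal to $3$ on $[0,\frac b2]$ and to $-\alpha'$ on $[\frac{3b}4,b]$, and a bump function $\psi$ supported in $(-\frac b{10},\frac b{10})$ and equal to $1$ near $0$. Replace $dx^2 + dy^2$ on $Q$ by
\[
\bigl(dx - \rho\,\psi(x)\,q'(y)\,dy\bigr)^2 + dy^2,
\]
and make the symmetric change for $\theta < 0$. Let $g'$ be the resulting metric on $Z$. The change is $O(\rho)$ in $C^2$ on the fixed Euclidean rectangle $Q$, so for small $\rho$ the path $\lambda^{2t}((1-t)g_1 + tg')$ shows that $g_1 \preceq \lambda^2g'$.

Near the curve $\{x = \rho q(y),\ 0 \le y \le b\}$, the new metric is $d(x - \rho q(y))^2 + dy^2$. Hence this curve has a product neighbourhood, and $y$ is its arc length. It starts orthogonally from the axis $\theta = 0$, at a point with $s < 4\rho$, and for $y \ge \frac{3b}4$ it runs along $\theta = 1$ with $s = y$. Together with its mirror image it forms a smooth arc of length $2b$. The product of this arc with $\partial F$ joins the two sheets to a closed two-sided hypersurface, which has a collar and is isometric to the double of $F$.
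\end{proof}

We use case~(i) to produce the surface from which the doubling starts. Let $c$ be a finite union of disjoint separating simple closed geodesics in a closed surface of curvature at most $\kappa$, where $\kappa > 0$. A {\em chord\/} of $c$ is a simple geodesic segment that meets $c$ exactly in its endpoints, and orthogonally. By Klingenberg's classical argument, if the normal injectivity radius $r$ of $c$ is less than $\pi/(2\sqrt\kappa)$, then $c$ has a chord of length $2r$.

\begin{lem} \label{lem:torus}
For every sufficiently small $\varepsilon > 0$ there is a realizable {\rm CAT(1)} torus $\Sigma_0$ containing $400$ disjoint closed discs with the following properties. Their boundary circles are $\pi$-convex and have disjoint collars of width $2\varepsilon$. Some point $p$ outside the discs and collars is joined to each circle by a curve of length at most $3\varepsilon$ that avoids the open discs and the other collars.
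\end{lem}

\begin{proof}
Put $\ell := 10^{-4}$. Take a realizable flat torus $(T,h_0)$ of injectivity radius greater than $10$, a point $p \in T$, and $400$ equally spaced rays from $p$. Let $F_j$ be the part of the $j$th ray at distances $[\varepsilon,4+\varepsilon]$ from $p$, and choose disjoint open rectangles $R_j \supset F_j$ within distance $\ell$ of $F_j$. Carry out the construction of Lemma~\ref{lem:double} in all $R_j$ simultaneously, with $\lambda = 2$ and $\rho < \varepsilon/4$ small. This gives simple closed geodesics $c_j$, bounding discs in $R_j$. Stretch very thin collars of the $c_j$ to width $2\varepsilon$. The resulting metric $h$ has curvature less than $9$ and satisfies $h_0 \preceq 4h$, and the $j$th ray reaches $c_j$ after length at most $3\varepsilon$.

We claim that $(T,h)$ contains no curve $\gamma$ of length less than $\ell$ that is a closed geodesic or a chord of one of the $c_j$. Such a curve would lie in an $h_0$-disc $B$ of radius $2\ell$. Let $R_j^*$ be the middle part $\{s \ge \frac12\}$ of $R_j$.

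Suppose first that $B$ meets some $R_j^*$. Then $B$ meets no other rectangle, and in the Cartesian coordinates $(\xi,z)$ of $R_j$ the metric on $B$ has the form $d\xi^2 + w(\xi,z)^2dz^2$. The lines $z = \text{const}$ are geodesics, so $z$ is strictly monotone along every other geodesic in $B$. Hence $\gamma$ is not closed, and it must run between $\theta = -1$ and $\theta = 1$. As $f(s) \ge \frac14$ on $B \cap R_j$, formula~\eqref{eq:wedge} shows that its length is at least $\frac14\int_{-1}^1\chi = \frac\pi4$, a contradiction.

Suppose now that $B$ misses all $R_j^*$. Outside these sets, the curvature is nonpositive except on the copies of $Q$, where it is $O(\rho)$. So for small $\rho$ its positive part has integral less than $\pi$ there. If $\gamma$ is closed, it contains a simple geodesic loop, which by Gauss--Bonnet bounds a disc in $B$ of total curvature at least $\pi$. If $\gamma$ is a chord of $c_j$, its endpoints are joined by an arc of $c_j$ within one component $R$ of $R_j \setminus R_j^*$. This arc and $\gamma$ bound a disc in the simply connected set $B \cup R$. The rest of $c_j$ meets $R_j^*$ and thus lies outside the disc. Hence the disc has two right angles and total curvature $\pi$. Both cases are impossible, and the claim follows.

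Let $\Sigma_0$ be $(T,h)$ with lengths multiplied by $2\pi/\ell$, and rename $\varepsilon$ accordingly. By Lemma~\ref{lem:basic}, $\Sigma_0$ is realizable. It has curvature at most $1$ and no closed geodesic shorter than $2\pi$, so it is CAT(1) by Proposition~II.4.16 in~\cite{BH}. Each $c_j$ has normal injectivity radius at least $\pi$. Along a geodesic of length less than $\pi$ with endpoints on $c_j$, the function $u = \sin d(\,\cdot\,,c_j)$ therefore satisfies $u'' + u \ge 0$ wherever it is positive. By Sturm comparison $u$ vanishes, so $c_j$ is $\pi$-convex.
\end{proof}

\begin{pro} \label{pro:sphere}
For every sufficiently small $\varepsilon > 0$ there exist a metric $g \succeq \grd$ on $S^3$, a graph $(V,E_0 \cup E_1)$ with the property stated in Lemma~\ref{lem:graph}, and points $p_v \in S^3$, $v \in V$, such that
\[
d_g(p_u,p_v) \le 12\varepsilon \ \text{ for $uv \in E_0$}, \qquad d_g(p_u,p_v) \ge 1 \ \text{ for $uv \in E_1$}.
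\]
\end{pro}

\begin{proof}
Let $P$ be the torus $\Sigma_0$ of Lemma~\ref{lem:torus} with the $400$ open discs removed, and fix an integer $m \ge \max\{3,2/\varepsilon\}$. We construct closed connected surfaces $\Sigma_0,\Sigma_1,\ldots$, each consisting of discs and copies $P_v$ of $P$. Every boundary circle of $P_v$ is either glued by the identity to the corresponding circle of another copy, or it is {\em free}, that is, capped by its original disc. The copies and the glued circles are the vertices and edges of a graph $\Gamma_k$. We maintain the following properties:
\begin{enumerate}
\item[(a)] $\lambda\Sigma_k$ is realizable for every $\lambda > 1$;
\item[(b)] $\Sigma_k$ is CAT(1), and every free circle is $\pi$-convex;
\item[(c)] $\Gamma_k$ has no cycle of length at most $m$.
\end{enumerate}
They hold for $k = 0$. Note that all circles have disjoint collars of width $2\varepsilon$.

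Given $\Sigma_k$, choose a maximal set $S$ of vertices that possess a free circle and have mutual distances at least $m$ in $\Gamma_k$. Select one free circle at each vertex in $S$. Let $F$ be $\Sigma_k$ minus the open discs capping the selected circles, and let $\Sigma_{k+1}$ be the double of $F$. Thus $\Gamma_{k+1}$ consists of two copies of $\Gamma_k$ and an edge between the two copies of each vertex in $S$. A new cycle contains a path in $\Gamma_k$ between distinct vertices of $S$, which gives~(c).

A curve between two selected circles crosses at least $m$ collars and so has length greater than $\pi$. Hence $\partial F$ is $\pi$-convex in $\Sigma_k$, and consequently so is $F$. By Reshetnyak's theorem (see Chapter~9 in~\cite{AKP}), gluing two CAT(1) spaces along isometric complete $\pi$-convex subsets yields a CAT(1) space in which both pieces are $\pi$-convex. This gives~(b). Furthermore, $\partial F$ has no chord shorter than $\pi$, so its normal injectivity radius in $\Sigma_k$ is at least $\frac\pi2$. Lemma~\ref{lem:double}, applied to $N = \sqrt\lambda\,\Sigma_k$ with the factor $\sqrt\lambda$, now gives~(a).

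By the maximality of $S$, there are at most $400^{m+1}|S|$ free circles in $\Sigma_k$. So each step multiplies the average number of free circles per vertex by at most $1 - 400^{-m-1}$. We stop as soon as this average is at most $200$. Then $\Gamma_k = (V,E)$ is a simple graph with $|E| \ge 100\,|V|$. Partition $E$ according to Lemma~\ref{lem:graph}, and let $p_v \in P_v$ be the copy of $p$. In $2\Sigma_k$, stretch the collars of the edges in $E_1$ to width $1$. The resulting surface $\Sigma$ is realizable by Lemma~\ref{lem:basic}. For $uv \in E_0$ we have $d_\Sigma(p_u,p_v) \le 12\varepsilon$. For $uv \in E_1$, a curve from $p_u$ to $p_v$ crosses either the collar of $uv$ or, by~(c), at least $m$ other collars, so $d_\Sigma(p_u,p_v) \ge 1$. Finally, realize $\Sigma$ in $S^3$ and stretch its collar to width at least $2$. Then both estimates hold in $S^3$.
\end{proof}


We proceed to convert an expanding family on $S^3$ into a negatively curved metric on $\R^4$, written in polar coordinates.

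\begin{pro} \label{pro:cone}
Let $g \succeq \grd$ and $r_1 > 1$. Then $\R^4$ carries a smooth metric $dr^2 + \sinh^2(r)\,k(r)$ with $\sec \le -\frac14$ such that $k(r) = \grd$ for all small and all large $r$, and $g \le k(r) \le 81g$ for $1 \le r \le r_1$.
\end{pro}

\begin{proof}
Parametrize a path from $\grd$ to $g$ as $(g_t)_{t \in [-1,1]}$ with $g_t = \grd$ for $t \le 0$, and put $k_t := 9^{t+1}g_t$. The self-adjoint endomorphism $B_t := k_t^{-1}\partial_tk_t$ satisfies $B_t \ge \log 9 > 2$. For $t \le 0$ it is a constant multiple of the identity, and $\sec(k_t) \le 1$. For $t \ge 0$ we have $\sec(k_t) \le 1 - c$. Here and below, $c,C > 0$ depend only on the path. For a small $\delta > 0$, choose a smooth convex function $\tau \colon (-\infty,0] \to [-1,1]$ with $\tau = -1$ near $-\infty$, $\tau(0) = 1$, and $0 \le \tau' \le \delta$. Put $t(r) := \tau(\log\tanh\frac r2)$, so that
\[
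t' = \frac{\tau'}{\sinh r}, \qquad t'' \ge -t'\coth r.
\]
The metric $G := dr^2 + \sinh^2(r)\,k_{t(r)}$ is hyperbolic near the origin. For $r \ge 1$ we have $t(r) \ge 1 - \delta$, and hence $g \le k_{t(r)} \le 81g$ if $\delta$ is small.

We show that $\sec(G) \le -1$. The sphere of radius $r$ has shape operator $S = \coth r + \frac12t'B \ge \coth r$. The radial curvature operator is $-(S' + S^2)$, and for small $\delta$,
\[
S' + S^2 = 1 + \bigl(\tfrac12t'' + t'\coth r\bigr)B + t'^2\bigl(\tfrac12\partial_tB + \tfrac14B^2\bigr) \ge 1 + \frac{\tau'}{2\sinh^2r}.
\]
By the Gauss equation, planes tangent to the sphere have curvature at most
\[
\frac{\max\sec(k_t)}{\sinh^2r} - \coth^2r = -1 - \frac{1 - \max\sec(k_t)}{\sinh^2r}.
\]
By the Codazzi equation, the components of the curvature tensor with exactly one radial entry are bounded by $2|\nabla S| \le C\tau'/\sinh^2r$, where $\nabla$ is the connection of the sphere, and they vanish if $t \le 0$. Every tangent plane is spanned by vectors $Y$ and $a\,\partial_r + bX$, where $a^2 + b^2 = 1$ and $X,Y$ are orthonormal and tangent to the sphere. Where $t \ge 0$, its curvature $K$ thus satisfies
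\[
(K + 1)\sinh^2r \le -\tfrac12\tau'a^2 + 2C\tau'|ab| - cb^2 \le 0,
\]
provided that $\delta \le c/(2C^2)$. Where $t \le 0$, the same holds with the last two terms omitted.

Finally, put $k(r) := (1 - \psi(r/R))\,k_{t(r)} + \psi(r/R)\,\grd$, where $R > r_1$ and $\psi \colon \R \to [0,1]$ is smooth, with $\psi = 0$ on $(-\infty,1]$ and $\psi = 1$ on $[2,\infty)$. These metrics lie in a compact family independent of $R$. On $\{r \ge R\}$, their first two $r$-derivatives tend to zero in $C^\infty(S^3)$, uniformly as $R \to \infty$. By the same three equations, all sectional curvatures on this region tend uniformly to $-1$. So any large $R$ will do.
\end{proof}

\begin{thm} \label{thm:negative}
For every $n \ge 4$ there is an $n$-dimensional Hadamard manifold with $\sec \le -1$ that admits no coarse embedding into a Hilbert space and has infinite asymptotic dimension. In particular, its Nagata dimension is infinite.
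\end{thm}

\begin{proof}
For every large integer $i$, apply Proposition~\ref{pro:sphere} with $\varepsilon = (108\sinh 2i)^{-1}$, and then Proposition~\ref{pro:cone} with $r_1 = 3i$. In the resulting manifold $M_i$, put $x_v := (2i,p_v)$. Then
\begin{equation} \label{eq:pairs}
d(x_u,x_v) \le 1 \ \text{ for $uv \in E_0$}, \qquad d(x_u,x_v) \ge i \ \text{ for $uv \in E_1$}.
\end{equation}
The first bound is $9 \cdot 12\varepsilon\sinh 2i$. For the second, a curve from $x_u$ to $x_v$ either leaves the shell $\{i \le r \le 3i\}$, or it stays there and has length at least $\sinh(i)\,d_g(p_u,p_v)$.

Outside a large ball, $M_i$ coincides with the hyperbolic space $\Hy^4$. Choose balls of the corresponding radii in $\Hy^4$, at mutual distances at least $1$, and replace the metric on the $i$th ball by that of $M_i$. This gives a complete metric on $\R^4$ with $\sec \le -\frac14$. In this Hadamard manifold $M$, the estimates~\eqref{eq:pairs} hold for all large $i$, for the same reasons as before. By Lemma~\ref{lem:graph}, if a map $\varphi$ from $M$ to a Hilbert space satisfies $\|\varphi(x) - \varphi(y)\| \le 1$ whenever $d(x,y) \le 1$, then there are arbitrarily distant points whose images are at distance at most $300$. Every coarse embedding could be rescaled to such a map, so there is none.

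Suppose that $\cC$ is a $D$-bounded cover of $M$ of $s$-multiplicity at most $m$. Then
\begin{equation} \label{eq:cover}
\varphi(x) := \frac1{\sqrt{2m}}\bigl(\max\{0,s - d(x,C)\}\bigr)_{C \in \cC}
\end{equation}
is a $1$-Lipschitz map into $\ell^2(\cC)$, and $\|\varphi(x) - \varphi(y)\| \ge s/\sqrt{2m}$ whenever $d(x,y) > D + s$. Hence $s \le 300\sqrt{2m}$. Thus no $m$ works for all $s$, and the asymptotic dimension is infinite.

Halving all lengths gives a metric $G$ with $\sec \le -1$ and settles the case $n = 4$. The warped product $dt^2 + \cosh^2(t)\,G$ on $\R \times M$ again has $\sec \le -1$ and contains $(M,G)$ isometrically, so the general case follows by induction.
\end{proof}

\begin{thm} \label{thm:bounded}
For every $n \ge 4$ there is an $n$-dimensional Hadamard manifold with $-1 \le \sec \le 0$ and infinite Nagata dimension.
\end{thm}

\begin{proof}
Multiply the lengths in $M_i$ by a factor $\lambda_i \ge 1$ so large that $\sec \ge -1$. Outside a ball, the metric then has the form $(1 + a\rho^2)^{-1}d\rho^2 + \rho^2\grd$ with $a = \lambda_i^{-2}$. Far out, let $a$ increase to $1$ as a function of $\rho$, with $0 \le \rho a' \le 2$. The tangential and radial curvatures are $-a$ and $-a - \frac12\rho a'$. So the new manifold has $-2 \le \sec < 0$, and outside a ball it is isometric to the complement of a ball in $\Hy^4$. Insert these manifolds into $\Hy^4$ as before. Now~\eqref{eq:pairs} holds with the bounds $\lambda_i$ and $i\lambda_i$. Suppose that for every $s$ there is a $cs$-bounded cover of $s$-multiplicity at most $m$. Take $s = 301\sqrt{2m}\,\lambda_i$ and $\varphi$ as in~\eqref{eq:cover}. Then $\varphi/\lambda_i$ contradicts Lemma~\ref{lem:graph} once $i > 301\sqrt{2m}\,(c+1)$. It remains to rescale and to take the product with $\R^{n-4}$.
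\end{proof}


\medskip
We now turn to Lipschitz retractions; what follows is independent of the above. A metric space $X$ is called an {\em absolute $C$-Lipschitz retract\/} if each metric space containing $X$ isometrically can be retracted onto $X$ by a $C$-Lipschitz map. The {\em dimension} of a complete CAT(0) space $X$ is the supremum of the topological dimensions of its compact subsets. By Kleiner~\cite{Kl}, it equals the geometric dimension. In particular, if it is at most $n$, then the spaces of directions have dimension at most $n - 1$, and every tangent cone $T$ is a complete CAT(0) space of dimension at most $n$. Helly's theorem then holds in $T$: finitely many convex sets have a common point if any $n+1$ or fewer of them do (see Theorem~1.1 in~\cite{I}).

We write $0$ for the vertex of $T$, and we put $|u| := d(0,u)$ and $\la v,u\ra := |v||u|\cos\angle(v,u)$. The function $\la v,\cdot\,\ra$ is concave, because for $|v| = 1$ its negative is a Busemann function. The following lemma expresses that $T$ has no room for many balanced and almost orthogonal distributions of directions.

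\begin{lem} \label{lem:directions}
Let $T$ be a tangent cone of a complete {\rm CAT(0)} space of dimension at most $n$. Let $y_1,\ldots,y_k$ be independent random variables with finitely many values, each of positive probability. For every $j$, let $v_j \in T$ and $e_{ij} \in \R$, for $i < j$, be functions of $y_j$, with $|v_j| \in \{0,1\}$ and $|v_k| = 1$. Suppose that
\begin{enumerate}
\item[\rm (a)] $\sum_j \Ex\la v_j,u\ra \le 0$ for all $u \in T$;
\item[\rm (b)] $\sigma_{ij} := e_{ij} + \la v_i,v_j\ra \ge 0$ for all $i < j$, and $\sigma_{ik} \ge 1$ whenever $v_i = 0$.
\end{enumerate}
Put $\eta := \sum_{i<j}\Ex\,e_{ij}$. If $k = n+2$, then $\eta > (2k)^{-12}$. If $T = \R^n$ and $k = 12n+1$, then $\eta > k/4$.
\end{lem}

\begin{proof}
Put $\phi_i(u) := \Ex\la v_i,u\ra$ and $\beta_i := \sup_{|u| \le 1}\phi_i(u)$. The barycentre $b_i$ of $v_i$ minimizes $|u|^2 - 2\phi_i(u)$, so by homogeneity $|b_i| = \beta_i$ and $\phi_i(b_i) = \beta_i^2$. For $j \ne i$, Jensen's inequality in CAT(0) spaces~\cite{Stu}, applied to the concave function $\phi_j$, gives $\phi_j(b_i) \ge \Ex\la v_i,v_j\ra$. Using~(a) for $u = b_i$ and summing over $i$, we get $\sum_i\beta_i^2 + 2\sum_{i<j}\Ex\la v_i,v_j\ra \le 0$, that is,
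\begin{equation} \label{eq:defect}
\sum_{i<j}\Ex\,\sigma_{ij} + \frac12\sum_i\beta_i^2 \le \eta.
\end{equation}
By~(b), all terms are nonnegative, and $\Pb(v_i = 0) \le \Ex\,\sigma_{ik}$ for $i < k$.

Suppose first that $T = \R^n$ and $\eta \le k/4$. Let $C_i$ be the covariance matrix of $v_i$, and put $C := \sum_iC_i$. As $\tr C_i = 1 - \Pb(v_i = 0) - \beta_i^2$, we have $\tr C \ge k - 2\eta \ge k/2$. For $i < j$, the variable $\la v_i - b_i,v_j\ra$ equals $\sigma_{ij} - \Ex(\sigma_{ij} \mid y_j)$ and has modulus at most $2$. Therefore
\[
\tr(C_iC_j) \le \Ex\la v_i - b_i,v_j\ra^2 \le 4\,\Ex\,\sigma_{ij}.
\]
It follows that $k^2/(4n) \le \tr(C^2) \le k + 8\eta \le 3k$, so $k \le 12n$.

In the general case, suppose that $k = n+2$ and $\eta \le (2k)^{-12}$. Put $\delta := (4k^2)^{-1}$ and $\beta := (36k^6)^{-1}$. By~\eqref{eq:defect}, the numbers $\eta$, $\beta_i$ and $\Pb(v_i = 0)$ are at most $\beta$. Averaging $\sigma_{ij} \ge 0$ over $y_i$ gives $e_{ij} \ge -\beta$, and hence $\sum_{i<j}\Ex\max\{e_{ij},0\} \le k^2\beta$. Call a value of $y_j$ {\em good\/} if $v_j \ne 0$ and $e_{ij} \le \delta$ for all $i < j$, and let $G_j$ be the set of the corresponding unit vectors $v_j$. By~(b),
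\begin{equation} \label{eq:angles}
\la v,v'\ra \ge -\delta \quad \text{for $v \in G_i$, $v' \in G_j$, $i \ne j$.}
\end{equation}
By Markov's inequality, $y_j$ fails to be good with probability $p \le (1 + 4k^4)\beta$, and so $\beta + 2p \le \delta$. No $u$ in the unit ball satisfies $\la v,u\ra > \delta$ for all $v \in G_j$, since otherwise $\phi_j(u) > (1-p)\delta - p \ge \beta$. By Helly's theorem, the same is true for a subset $G_j' \subset G_j$ with at most $n+1$ elements. In other words, the set
\[
\bigl\{t \in \R^{G_j'} : \text{there is $u$ with $|u| \le 1$ and $t_v \le \la v,u\ra$ for all $v \in G_j'$}\bigr\},
\]
which is convex, misses $(\delta,\infty)^{G_j'}$. Separating the two sets, we find weights $a_v \ge 0$ with sum $1$ such that
\begin{equation} \label{eq:weights}
\sum_{v \in G_j'}a_v\la v,u\ra \le \delta \quad \text{whenever $|u| \le 1$.}
\end{equation}
Choose $w_j \in G_j'$ of weight at least $1/k$.

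Let $K_j$ be the convex hull of $\{w_i : i \ne j\}$. By~\eqref{eq:angles} and concavity, $\la v,\cdot\,\ra \ge -\delta$ on $K_j$ for all $v \in G_j$, so~\eqref{eq:weights} yields $\la w_j,\cdot\,\ra \le 2k\delta$ on $K_j$. Any $n+1$ of the $n+2$ sets $K_j$ share one of the points $w_i$. By Helly's theorem they all contain a point $u$, and $\sum_j\la w_j,u\ra \le 2k^2\delta = \frac12$. On the other hand, the concave function $\sum_j\la w_j,\cdot\,\ra$ is at least $1 - k\delta > \frac12$ at every $w_i$, and hence at $u$. This is a contradiction.
\end{proof}

To construct a Lipschitz extension, we impose $k$ Lipschitz conditions with geometrically growing constants at once, each up to an additive error, and we minimize a weighted sum of the errors. If the last error does not vanish, the active constraints give a configuration excluded by Lemma~\ref{lem:directions}.

\begin{thm} \label{thm:alr}
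Let $X$ be a complete {\rm CAT(0)} space of dimension at most $n$, and put $C := (2n+4)^{13(n+1)}$. Then for every metric space $W$ and every nonempty $V \subset W$, each $1$-Lipschitz map $f \colon V \to X$ has a $C$-Lipschitz extension to $W$. In particular, $X$ is an absolute $C$-Lipschitz retract. If $X$ is an $n$-dimensional Hadamard manifold, then this holds with $C = 5^{12n}$.
\end{thm}

\begin{proof}
Put $k := n+2$ and $\lambda := (2k)^{13}$ in the general case, and $k := 12n+1$ and $\lambda := 5$ for a manifold. Let $s_j := \lambda^{j-1}$ for $j = 1,\ldots,k$. In either case $C = s_k$, and the lower bound for $\eta$ in Lemma~\ref{lem:directions} is at least $k/(\lambda-1) \ge \sum_{i<j}s_i/s_j$.

Assume first that $W$ is finite and that $U := W \setminus V$ is nonempty. Denote the metric of $W$ by $\rho$. We consider pairs $(g,D)$, where $g \colon W \to X$ extends $f$ and $D = (D_1,\ldots,D_k)$ consists of real functions on $W$ that vanish on $V$. Call such a pair {\em feasible} if
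\begin{equation} \label{eq:feasible}
c_j(x,y) := d(g(x),g(y)) - s_j\rho(x,y) - D_j(x) - D_j(y) \le 0
\end{equation}
for all $j$ and all $x,y \in W$. For $x = y$ this says that $D_j \ge 0$, and for $x,y \in V$ it holds automatically. Each $c_j(x,y)$ is a convex function of $(g,D) \in X^U \times \R^{k|U|}$.

Fix a closed ball $B \supset f(V)$ of radius $R$. Let $\cD$ be the set of all $D$ with values in $[0,2R]$ such that $(g,D)$ is feasible for some $g \colon W \to B$. This set is nonempty and convex. It is also compact, because a decreasing sequence of nonempty bounded closed convex sets in the complete CAT(0) space $X^U$ has nonempty intersection. Let $\Delta$ be the simplex of probability measures on $U$. Assign to $(D,\mu) \in \cD \times \Delta$ the set of all $(D',\mu')$ such that
\[
\text{$D'$ minimizes $\sum_{x,j}\mu(x)D_j'(x)$ on $\cD$}, \qquad \text{$\mu'$ maximizes $\sum_x\mu'(x)D_k(x)$ on $\Delta$}.
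\]
This correspondence has closed graph and nonempty convex values, so by Kakutani's theorem it has a fixed point $(D,\mu)$. Choose $g$ such that $(g,D)$ is feasible. If $D_k = 0$, then $g$ is $s_k$-Lipschitz, as desired. Suppose that $D_k \ne 0$. Then $D_k(x) > 0$ whenever $\mu(x) > 0$.

The pair $(g,D)$ minimizes $\sum_{x,j}\mu(x)D_j(x)$ among all feasible pairs, since feasibility is preserved when one projects the map onto $B$ and truncates the functions at $2R$. The constraints with $(x,y) \notin V \times V$ can all be satisfied strictly. Hence the Kuhn--Tucker theorem applies; its usual proof separates two convex sets in a Euclidean space and needs only convexity along geodesics. It provides multipliers $m_j(x,y) \ge 0$, which we may take symmetric in $x,y$ and zero on $V \times V$, such that $(g,D)$ minimizes
\[
\sum_{x,j}\mu(x)D_j(x) + \frac12\sum_{x,y,j}m_j(x,y)\,c_j(x,y)
\]
among all pairs, and such that equality holds in~\eqref{eq:feasible} whenever $m_j(x,y) > 0$. Varying $D_j(x)$, we obtain
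\begin{equation} \label{eq:marginal}
\sum_{y \in W}m_j(x,y) = \mu(x) \quad \text{for all $x \in U$ and all $j$.}
\end{equation}

Let $i < j$. If $x \ne y$ and $m_j(x,y) > 0$, then $d(g(x),g(y)) \ge s_j\rho(x,y) > 0$, and we put
\[
e_{ij}(x,y) := \frac{s_i\rho(x,y) + D_i(y) - D_i(x)}{d(g(x),g(y))}.
\]
Otherwise put $e_{ij}(x,y) := 0$. Then $e_{ij}(x,y) + e_{ij}(y,x) \le 2s_i/s_j$, and the symmetry of $m_j$ gives
\[
\sum_{x,y \in W}m_j(x,y)\bigl(e_{ij}(x,y) - s_i/s_j\bigr) \le 0.
\]
If $x \in V$ and $m_j(x,y) > 0$, then $D_i(x) = 0$, so $e_{ij}(x,y) \ge 1$ by~\eqref{eq:feasible}. Therefore the inequality remains true when the sum is restricted to $x \in U$. Summing over $i < j$ and using~\eqref{eq:marginal}, we find a point $x \in U$ with $\mu(x) > 0$ such that
\begin{equation} \label{eq:small}
\sum_{i<j}\Ex\,e_{ij}(x,y_j) \le \sum_{i<j}s_i/s_j,
\end{equation}
where $y_1,\ldots,y_k$ are independent and $y_j$ has the law $m_j(x,\cdot\,)/\mu(x)$.

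Let $T$ be the tangent cone at $g(x)$. Let $v_j \in T$ be the direction towards $g(y_j)$ if $y_j \ne x$, and put $v_j := 0$ otherwise. As $D_k(x) > 0$, we have $m_k(x,x) = 0$ and so $|v_k| = 1$. We check the hypotheses of Lemma~\ref{lem:directions} for $e_{ij} := e_{ij}(x,y_j)$. The point $g(x)$ minimizes $\sum_j\sum_{y \ne x}m_j(x,y)\,d(\,\cdot\,,g(y))$, so~(a) follows from the first variation formula. In~(b), we have $\sigma_{ij} = 0$ if $y_j = x$. If $y_j \ne x$, subtract the equality $c_i(x,y_i) = 0$ from the inequality $c_i(y_j,y_i) \le 0$. By the triangle inequality for $\rho$, this gives
\[
d(g(y_j),g(y_i)) - d(g(x),g(y_i)) \le e_{ij}\,d(g(x),g(y_j)).
\]
For $y_i = x$, it follows that $\sigma_{ij} = e_{ij} \ge 1$. For $y_i \ne x$, the left side is at least $-\la v_i,v_j\ra\,d(g(x),g(y_j))$, by the convexity of $d(\,\cdot\,,g(y_i))$ and the first variation formula; thus $\sigma_{ij} \ge 0$. Now Lemma~\ref{lem:directions} contradicts~\eqref{eq:small}. This proves the theorem for finite $W$.

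For general $W$, fix $x_0 \in V$, and for every finite set $W' \subset W$ containing $x_0$ choose a $C$-Lipschitz extension of $f|_{V \cap W'}$ to $W'$. Take the limit along an ultrafilter on the collection of these sets that contains $\{W' : x \in W'\}$ for each $x \in W$. This is a $C$-Lipschitz extension of $f$ with values in an ultrapower of $X$. The ultrapower is a CAT(0) space in which $X$ is complete and convex, so we may compose with the $1$-Lipschitz nearest point projection onto $X$.
\end{proof}

The constant in Theorem~\ref{thm:alr} must depend on $n$, since the optimal constant for $\R^n$ is of order $\sqrt n$ (see~\cite{BeL}). We have not determined its optimal growth. We also do not know whether a Hadamard manifold of bounded curvature, as in Theorem~\ref{thm:bounded}, can have infinite asymptotic dimension.


\end{document}
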